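\documentclass{amsart}
\usepackage{amssymb, enumerate}
\usepackage{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\begin{document}

\title{FIXED-BASE EXPONENTIATION BELOW THE QUADRATIC BARRIER}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We prove that for every $n$-bit modulus $N$ and every unit $g$, the map $e \mapsto g^e \bmod N$ has Boolean circuits of size $n^{3/2}$, up to logarithmic factors. When polynomially many exponents are treated together, the size falls to $n^{1+\ve}$ per exponent.

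 For a finite field of fixed characteristic and degree $n$, we show that the powers of any fixed element are computed by circuits of almost linear size. The earlier bounds for all three problems were quadratic, up to logarithmic factors. Our results are unconditional. The circuits depend on the base, and their construction involves discrete logarithms.
\end{abstract}

\maketitle

\section{Introduction}
 \label{sect:intro}

 The first half of this paper (Sections \ref{sect:factorbases} and \ref{sect:modN}) concerns the cost of computing $g^e \bmod N$ when the $n$-bit modulus $N$ and the base $g$ are known in advance, and only the $n$-bit exponent $e$ varies.

 We begin with what is known. Repeated squaring takes $O(n)$ multiplications modulo $N$. A table of powers of $g$ reduces this to $O(n/\log n)$, as shown by Brickell, Gordon, McCurley and Wilson \cite{bgmw}; see also \cite{limlee}. Pippenger \cite{pippenger80} obtains the same saving per exponent when polynomially many exponents are treated together. Multiplications alone can do no better. Indeed, if the table has polynomial size, then each multiplication is specified by $O(\log n)$ bits, while $g$ may have $2^{\Omega(n)}$ distinct powers. All these methods therefore cost $n^2$ bit operations, up to logarithmic factors.

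 The question is whether the exponent $2$ belongs to the problem or only to the methods. We measure cost by the size of a Boolean circuit. This accounts for the stored table and for the work done once $e$ is known, but not for the work of preparing the table. Special moduli, such as powers of a small prime, are easy. For a general modulus we know of no earlier bound of the form $n^{2-\delta}$ with $\delta > 0$, even on average over polynomially many exponents. In what follows, $\Ot$ hides logarithmic factors.

 \begin{theorem}
  \label{thm:intro1}
  Let $2 \le N < 2^n$, let $g \in (\ZZ/N\ZZ)^\times$, and consider exponents in $[0, 2^n)$.
  \begin{enumerate}[(i)]
   \item The map $e \mapsto g^e$ is computed by a circuit of size $\Ot(n^{3/2})$.
   \item For every $\ve > 0$ there is a constant $c$, depending only on $\ve$, such that for all $k \ge n^c$ the map $(e_1, \dots, e_k) \mapsto (g^{e_1}, \dots, g^{e_k})$ is computed by a circuit of size $O_\ve(k n^{1+\ve})$.
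  \end{enumerate}
 \end{theorem}

 Both parts are cases of the trade-off in Theorem \ref{thm:tradeoff}. Part (ii) is best possible apart from the $\ve$, since the input has $kn$ bits.

 The proof writes a few powers of $g$ as products of short integers, with short exponents. Computing $g^e$ then becomes a matrix--vector product followed by a cheap product of powers. That such products of powers are cheap is the observation behind Regev's quantum factoring algorithm \cite{regev}, which was extended to discrete logarithms in \cite{ekeragartner}. Regev uses about $\sqrt n$ integers and exponents of about $\sqrt n$ bits, and relies on a conjecture about their multiplicative relations. Pilatte \cite{pilatte} proved a version of that conjecture using zero-density estimates. Our Theorem \ref{thm:factorbase} supplies $\Ot(n/t)$ integers and exponents of $t + O(\log n)$ bits, for every $t$ between $2$ and $\sqrt n$. At $t = \sqrt n$ it is a variant of Pilatte's theorem, so what is new in part (i) is the application to classical circuits. Part (ii) needs small values of $t$. We reach these, with no hypothesis on $L$-functions, by using primes of many different lengths at once.

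 In Section \ref{sect:fields} we turn to finite fields $\FF_{p^n}$. For fixed $p$, about $n/\log n$ multiplications are again needed, even if the Frobenius map is free \cite{gathen91}. The algorithms of Gao, von zur Gathen, Panario and Shoup \cite{ggps} use $n^2$ bit operations up to logarithmic factors, as does the method of Gao and Vanstone \cite{gaovanstone} for a special fixed base. Here we can treat a single exponent at almost linear cost.

 \begin{theorem}
  \label{thm:intro2}
  Fix a prime $p$. For every $n$ and every $g \in \FF_{p^n}^\times$, the map $e \mapsto g^e$ on $[0, p^n)$ is computed by a circuit of size $\Ot(n)$ if the output is written in any given normal basis. It is computed by a circuit of size $O_\ve(n^{1+\ve})$ if the output is written in any given polynomial basis.
 \end{theorem}

 The dependence on $p$ is given in Theorem \ref{thm:fields}. If $g$ is primitive then $\Omega(n)$ gates are necessary, so this settles the problem in fixed characteristic. In a Kummer or Artin--Schreier extension, the conjugates of a linear polynomial are again linear. Cheng \cite{cheng} used this to compute discrete logarithms with a small sum of digits. Couveignes and Lercier \cite{CL08, CL09} found a substitute in other degrees, in which Frobenius acts as a translation on an elliptic curve. We use their model after a small extension of the field, as is done in \cite{KW22}.

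 Section \ref{sect:precomputation} treats the cost of finding the circuits. Those of Theorem \ref{thm:intro1}(i) can be built in expected polynomial time with oracles for factoring and discrete logarithms, and those of Theorem \ref{thm:intro2} in expected quasi-polynomial time. For Theorem \ref{thm:intro1}(ii) we prove existence only. We obtain nothing when the base is also part of the input, and we do not know whether the exponent $3/2$ can be lowered.

\section{Setup and notation}

 \subsection{Circuits}

  A \emph{circuit} is a Boolean circuit with gates of fan-in at most two, and its \emph{size} is its number of gates. A \emph{fixed} quantity is one on which the circuit may depend. Integers are written in binary, and the \emph{length} of an integer is its number of bits. Logarithms are to base $2$, and $\Ot(X)$ means $O(X (\log 2X)^C)$ for some constant $C$.

  A \emph{linear circuit} over a field uses only additions and multiplications by fixed scalars.

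 \subsection{Fast arithmetic}
  \label{sect:arithmetic}

  We use the following standard facts without further comment. For the first two see \cite[Chapters 8--10]{MCA}, and for the third see \cite[Theorem 13.20]{BCS}.
  \begin{itemize}
   \item For integers of total length $B$, the following have circuits of size $\Ot(B)$: the product of a list, division by a fixed integer, reduction modulo a fixed list of moduli, Chinese remaindering for fixed moduli, and conversion to a fixed radix.
   \item Addition and multiplication in $\FF_Q$, in a polynomial basis, have circuits of size $\Ot(\log Q)$. For polynomials of degree $O(w)$ over $\FF_Q$, multiplication and reduction modulo a fixed polynomial take $\Ot(w)$ additions and multiplications in $\FF_Q$. Multiplication by a fixed polynomial, and reduction modulo one, have linear circuits of size $\Ot(w)$.
   \item If an $a \times b$ matrix has a linear circuit of size $S$, then its transpose has one of size $O(S + a + b)$.
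  \end{itemize}

  The next result is needed only for output in a polynomial basis.

  \begin{theorem}[Kedlaya--Umans]
   \label{thm:KU}
   Let $\ve > 0$, and let $f, h \in \FF_Q[x]$ with $\deg h < \deg f = n$. The map $a \mapsto a(h) \bmod f$, on polynomials of degree less than $n$, has a circuit of size $O_\ve\big((n \log Q)^{1+\ve}\big)$.
  \end{theorem}

  The algorithm is that of \cite{KU}. It is analysed for multitape Turing machines in \cite{HL20}, and the passage from such machines to circuits costs a logarithmic factor \cite{PF79}.

 \subsection{Matrix products}
  \label{sect:matrices}

  \begin{definition}
   Let $c \ge 0$ be an integer and let $1 < \gamma \le 2$. The pair $(c, \gamma)$ is \emph{admissible} if, for some integer $s \ge 2$, the product of an $s \times s$ matrix by an $s \times s^c$ matrix has a bilinear algorithm over $\QQ$ with at most $s^{c + \gamma}$ multiplications.
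  \end{definition}

  The schoolbook method shows that $(0, 2)$ is admissible. The pair $(1, 1.38)$ is admissible by \cite{CW90}. Lotti and Romani \cite{LR83} proved that the exponent $\omega(1,1,c)$ of this rectangular product satisfies $\omega(1,1,c) - c \to 1$ as $c \to \infty$. Hence for every $\ve \in (0, 1]$ there is a $c$ such that $(c, 1+\ve)$ is admissible.

  \begin{lemma}
   \label{lemma:matrix}
   Let $(c, \gamma)$ be admissible. The product of an $m \times m$ matrix by an $m \times k$ matrix, both with integer entries of length at most $\ell$, has a circuit of size $(k + m^c) \cdot \Ot(m^\gamma \ell)$. The implied constants depend only on $(c, \gamma)$.
  \end{lemma}

  \begin{proof}
   Padding with zeros, we may suppose that $m = s^h$. Cut the second matrix into $\lceil k/m^c \rceil$ blocks of $m^c$ columns. Clear denominators in the bilinear algorithm, so that it computes a fixed non-zero multiple of the product, and apply it recursively to each block.

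   A bilinear algorithm for a matrix product uses at least as many multiplications as there are entries in any one of the three matrices. So each of the $h$ levels of the recursion takes $O(m^{c+\gamma})$ arithmetic operations, and these act on integers of length $O(\ell + h)$. An exact division of each entry by a fixed integer of length $O(h)$ gives the result.
  \end{proof}

 \subsection{Elliptic curves and character sums}

  Section \ref{sect:fields} relies on two published theorems.

  \begin{theorem}[Waterhouse \cite{waterhouse}, R\"uck \cite{ruck}]
   \label{thm:ruck}
   Let $Q$ be a power of a prime $p$, and let $a$ be an integer prime to $p$ with $|a| \le 2\sqrt Q$. Then there is an elliptic curve $E/\FF_Q$ such that $E(\FF_Q)$ is cyclic of order $Q + 1 - a$.
  \end{theorem}

  \begin{theorem}[Katz \cite{katz}]
   \label{thm:katz}
   Let $L = \FF_Q(\xi)$ have degree $n \ge 2$ over $\FF_Q$, and let $\chi$ be a non-trivial character of $L^\times$. Then
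   \[ \Big| \sum_{c \in \FF_Q} \chi(\xi - c) \Big| \le (n-1)\sqrt Q. \]
  \end{theorem}

\section{Residue rings: short factor bases}
 \label{sect:factorbases}

 In this section $n \ge 4$, and $N < 2^n$ is a prime power. We write $G = (\ZZ/N\ZZ)^\times$, and $\widehat G$ for its group of characters. The group $\widehat G$ has a cyclic subgroup of index at most $2$. Hence for $k \ge 1$ the map $\chi \mapsto \chi^k$ on $\widehat G$ is at most $2k$-to-one.

 \subsection{Two moment estimates}

  For an integer $b$ with $2 \le b \le n$, let $\cP(b)$ be the set of primes below $2^b$ which do not divide $N$. For $\chi \in \widehat G$ put
  \[ \mu_b(\chi) = \frac{1}{|\cP(b)|} \sum_{a \in \cP(b)} \chi(a). \]
  Chebyshev's inequalities $2^{x} \le \binom{2x}{x} \le (2x)^{\pi(2x)}$ give $\pi(2^b) \ge 2^b/(2b)$. There are at least two primes below $2^b$, and at most one of them divides $N$. Therefore
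  \begin{equation}
   \label{eq:chebyshev}
   |\cP(b)| \ge \frac{2^b}{4b}.
  \end{equation}

  The first estimate uses the classical device of raising a short character sum to a high power.

  \begin{lemma}
   \label{lemma:moment}
   Let $u = \lceil n/b \rceil$. Then $\sum_{\chi \in \widehat G} |\mu_b(\chi)|^{2u} \le (16n)^u$.
  \end{lemma}

  \begin{proof}
   By orthogonality, the sum is $|G|$ times the probability that
   \[ a_1 \cdots a_u \equiv a_1' \cdots a_u' \pmod N \]
   for independent uniform elements $a_i, a_i'$ of $\cP(b)$. Fix the $a_i$. The integer $a_1' \cdots a_u'$ lies in $[1, 2^{bu}]$. As $N < 2^{bu}$, this interval contains at most $2 \cdot 2^{bu}/N$ integers of any one residue class. By unique factorisation, each of them arises from at most $u!$ tuples $(a_i')$. Using \eqref{eq:chebyshev} and $bu \le 2n$, we see that the sum is at most
   \[ \frac{2 \cdot 2^{bu}\, u!}{|\cP(b)|^u} \le 2 (4bu)^u \le 2(8n)^u \le (16n)^u. \qedhere \]
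  \end{proof}

  For the rest of the section we fix an integer $t$ with $2 \le t \le \sqrt n$.

  \begin{definition}
   An element $a \in G$ \emph{detects} a character $\chi$ if $|\chi(a) - 1| \ge 2^{-t-1}$.
  \end{definition}

  \begin{lemma}
   \label{lemma:smallball}
   Let $u = \lceil n/t \rceil$, and draw $2u$ independent uniform elements of $\cP(t)$. The expected number of characters detected by none of them is at most $(1024n)^u$.
  \end{lemma}

  \begin{proof}
   Let $\rho(\chi)$ be the proportion of elements of $\cP(t)$ which do not detect $\chi$. We must bound $\sum_\chi \rho(\chi)^{2u}$.

   Put $H = 2^t$. If $|z| = 1$ and $|z - 1| < 1/(2H)$, then $|z^k - 1| \le k/(2H)$ for all $k \ge 0$. The mean of $1, z, \dots, z^{H-1}$ is then within $1/4$ of $1$, so its squared modulus exceeds $1/2$. It follows that
   \[
    \frac{\rho(\chi)}{2} \le \frac{1}{|\cP(t)|} \sum_{a \in \cP(t)} \Big| \frac 1H \sum_{k=0}^{H-1} \chi(a)^k \Big|^2
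    \le \frac 1H + \max_{1 \le k < H} |\mu_t(\chi^k)|,
   \]
   where the second inequality comes from expanding the square. Thus $\rho(\chi)$ is at most four times the larger of the two terms on the right, and
   \[ \rho(\chi)^{2u} \le 16^u \Big( H^{-2u} + \sum_{k=1}^{H-1} |\mu_t(\chi^k)|^{2u} \Big). \]

   Now sum over $\chi$. We have $|G| \le H^{2u}$, and $\chi \mapsto \chi^k$ is at most $2k$-to-one. So Lemma \ref{lemma:moment} gives
   \[ \sum_\chi \rho(\chi)^{2u} \le 16^u \big( 1 + (H^2 - H)(16n)^u \big) \le 4^t (256n)^u. \]
   The lemma follows, since $t \le n/t \le u$.
  \end{proof}

 \subsection{Detecting all characters}

  We cannot rule out that some non-trivial characters are close to $1$ at all short primes. However, Lemma \ref{lemma:moment} shows that there are few such characters. Each time the length of the primes doubles, we shall therefore need only half as many of them.

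  Let $J$ be the largest integer with $2^J t \le n$. For $0 \le j \le J+1$ put
  \[ b_j = 2^j t, \qquad u_j = \lceil n/b_j \rceil, \qquad m_j = 12 u_j \lceil \log(64n) \rceil. \]
  Let $\cP_j = \cP(b_j)$ for $j \le J$, and let $\cP_{J+1}$ be the set of all integers in $[1, N)$ which are prime to $N$.

  \begin{definition}
   \label{def:random}
   A \emph{random factor base} is a list of independent uniform samples. It consists of a preliminary block of $2u_0$ elements of $\cP_0$, followed by a block of $m_j$ elements of $\cP_j$ for each $j = 0, \dots, J+1$.
  \end{definition}

  We have $u_j \le 2n/b_j$ for every $j$, and the elements of $\cP_j$ have length at most $b_j$. So the list has $O((n/t) \log n)$ members. Each of its $O(\log n)$ blocks has total length $O(n \log n)$.

  \begin{proposition}
   \label{prop:detect}
   With probability at least $1/2$, every non-trivial character of $G$ is detected by some member of a random factor base.
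  \end{proposition}

  \begin{proof}
   Let $X_{-1}$ be the set of characters detected by no member of the preliminary block. By Lemma \ref{lemma:smallball} and Markov's inequality, $|X_{-1}| \le 4(1024n)^{u_0}$ with probability at least $3/4$. Fix a preliminary block for which this holds.

   For $0 \le j \le J+1$, let $X_j$ be the set of characters whose mean over $\cP_j$ has modulus greater than $1/2$. Then $X_{J+1}$ contains only the trivial character, and Lemma \ref{lemma:moment} gives $|X_j| \le (64n)^{u_j}$ for $0 \le j \le J$. Since $u_{j-1} \le 2u_j$ for $j \ge 1$, we obtain
   \begin{equation}
    \label{eq:Xj}
    |X_{j-1}| \le (64n)^{2u_j} \qquad (0 \le j \le J+1).
   \end{equation}

   Suppose that $j \ge 0$ and $\chi \notin X_j$. The function $|\chi(a) - 1|^2 = 2 - 2\operatorname{Re}\chi(a)$ is at most $4$, and its mean over $\cP_j$ is at least $1$. Hence it is at least $1/4$ on a proportion at least $3/16$ of $\cP_j$, and these elements detect $\chi$. As $(13/16)^4 < 1/2$, the probability that no member of block $j$ detects $\chi$ is at most
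   \[ (13/16)^{m_j} \le (64n)^{-3u_j}. \]

   A non-trivial character detected by no member of the list lies in $X_{-1}$ and not in $X_{J+1}$. So it lies in $X_{j-1} \setminus X_j$ for some $j$. By \eqref{eq:Xj}, the probability that such a character exists is at most $(J+2)/(64n) \le 1/32$. The total probability of failure is therefore at most $1/4 + 1/32$.
  \end{proof}

 \subsection{Short exponents}

  \begin{theorem}
   \label{thm:factorbase}
   Let $N < 2^n$ be a prime power, and let $t$ be an integer with $2 \le t \le \sqrt n$. There are positive integers $a_1, \dots, a_m$, prime to $N$, such that:
   \begin{enumerate}
    \item $m = O((n/t) \log n)$, and the $a_i$ have total length $O(n \log^2 n)$;
    \item every element of $(\ZZ/N\ZZ)^\times$ has the form $a_1^{v_1} \cdots a_m^{v_m}$ with $0 \le v_i < 2^{t+3} n$.
   \end{enumerate}
   A random factor base has these properties with probability at least $1/2$.
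  \end{theorem}

  \begin{proof}
   We checked (1) after Definition \ref{def:random}. By Proposition \ref{prop:detect}, it remains to prove (2) for a list which detects every non-trivial character.

   Put $D = 2^{t+3}$. Let $v_1, \dots, v_m$ be independent random variables, each a sum of $n$ independent uniform elements of $\{0, \dots, D-1\}$. Let $y = \prod_i a_i^{v_i}$. If $a_i$ detects $\chi$, then
   \[ \Big| \frac 1D \sum_{k=0}^{D-1} \chi(a_i)^k \Big| \le \frac{2}{D\, |\chi(a_i) - 1|} \le \frac 12. \]
   So the expectation of $\chi(y)$ has modulus at most $2^{-n}$ for each non-trivial $\chi$. By Fourier inversion, $y$ takes any given value in $G$ with probability at least
   \[ |G|^{-1}\big(1 - |G|\, 2^{-n}\big) > 0. \qedhere \]
  \end{proof}

\section{Exponentiation modulo N}
 \label{sect:modN}

 \subsection{A lemma on products of powers}

  The following is the arithmetic step of \cite{regev}, stated for integers of unequal lengths.

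  \begin{lemma}
   \label{lemma:powerproduct}
   Fix $N < 2^n$ and positive integers $a_1, \dots, a_m$ of total length $B$. The map
   \[ (w_1, \dots, w_m) \longmapsto a_1^{w_1} \cdots a_m^{w_m} \bmod N \qquad (0 \le w_i < 2^\ell) \]
   has a circuit of size $\ell \cdot \Ot(B + n)$.
  \end{lemma}

  \begin{proof}
   Write $w_i = \sum_{s < \ell} w_{is} 2^s$ with $w_{is} \in \{0, 1\}$. The integer $A_s = \prod_i a_i^{w_{is}}$ is the product of a list of total length at most $B$. So $A_s \bmod N$ costs $\Ot(B + n)$ gates. The required value is $\prod_s A_s^{2^s}$, and Horner's rule obtains it with at most $2\ell$ multiplications modulo $N$.
  \end{proof}

 \subsection{The circuit}

  \begin{theorem}
   \label{thm:tradeoff}
   Let $(c, \gamma)$ be admissible. Let $2 \le N < 2^n$, $g \in (\ZZ/N\ZZ)^\times$ and $k \ge 1$. The map $(e_1, \dots, e_k) \mapsto (g^{e_1}, \dots, g^{e_k})$ on $[0, 2^n)^k$ has a circuit of size
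   \[ \big(k + n^{c/\gamma}\big) \cdot \Ot\big(n^{2 - 1/\gamma}\big). \]
   The implied constants depend only on $(c, \gamma)$.
  \end{theorem}

  \begin{proof}
   We may assume that $n \ge 4$. Suppose first that $N$ is a prime power. Let $t = \max(2, \lfloor n^{1 - 1/\gamma} \rfloor)$, which is at most $\sqrt n$, and let $r = \lceil n/t \rceil$. Take $a_1, \dots, a_m$ as in Theorem \ref{thm:factorbase}. Both $m$ and $r$ are $O(n^{1/\gamma} \log n)$. Fix an $m \times r$ matrix $V = (v_{ij})$, with $0 \le v_{ij} < 2^{t+3} n$, such that
   \begin{equation}
    \label{eq:table}
    g^{2^{tj}} \equiv \prod_{i=1}^m a_i^{v_{ij}} \pmod N \qquad (0 \le j < r).
   \end{equation}
   If $e = \sum_{j < r} d_j 2^{tj}$ with $0 \le d_j < 2^t$, then
   \[ g^e \equiv \prod_{i=1}^m a_i^{w_i} \pmod N, \qquad \text{where } w_i = \sum_{j < r} v_{ij} d_j. \]
   The integers $v_{ij}$, $d_j$ and $w_i$ all have length at most some $\ell = 2t + O(\log n)$.

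   The circuit first multiplies $V$ by the $r \times k$ matrix whose columns are the digit vectors of $e_1, \dots, e_k$. After padding $V$ to a square matrix, Lemma \ref{lemma:matrix} bounds the cost by
   \[ \big(k + n^{c/\gamma}\big) \cdot \Ot(nt). \]
   It then applies Lemma \ref{lemma:powerproduct} to each column of the result. Since $B = O(n \log^2 n)$, this costs $k \cdot \Ot(nt)$. As $nt = O(n^{2 - 1/\gamma})$, the theorem holds for prime powers.

   In general, write $N = \prod_\nu N_\nu$ with the $N_\nu$ coprime prime powers. Let $n_\nu$ be the larger of $4$ and the length of $N_\nu$. Then $n_\nu \le n$, and $\sum_\nu n_\nu \le 4n$ because $n_\nu \le 4 \log N_\nu$. Reduce each exponent modulo every $\varphi(N_\nu)$, apply the circuit for $N_\nu$, and recombine by Chinese remaindering. The first and last steps cost $\Ot(n)$ per exponent. The middle step is within the stated bound, since $\sum_\nu n_\nu^{2 - 1/\gamma} \le (4n)^{2 - 1/\gamma}$.
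  \end{proof}

  \begin{proof}[Proof of Theorem \ref{thm:intro1}]
   For (i), take $(c, \gamma) = (0, 2)$ and $k = 1$. For (ii), we may assume $\ve \le 1$. Choose $c$ such that $(c, 1 + \ve)$ is admissible, and note that $2 - 1/(1+\ve) < 1 + \ve$.
  \end{proof}

  \begin{example}
   Small batches already improve on the exponent $3/2$. The admissible pair $(1, 1.38)$ gives circuits of size $O(n^{1.28})$ per exponent as soon as $k \ge n^{0.73}$.
  \end{example}

\section{Finite fields}
 \label{sect:fields}

 The matrix $V$ above has no evident structure, and a circuit must store all of it. In a finite field, we shall instead use a factor base made of a few Frobenius orbits. The discrete logarithms along an orbit form a geometric progression, and the matrix product is replaced by a few integer multiplications.

 \subsection{Setup}
  \label{sect:fieldsetup}

  Let $p$ be any prime and let $K = \FF_{p^n}$, with $n \ge 3$. Let $d$ be the least integer prime to $n$ such that $Q = p^d$ satisfies $Q \ge 16 n^2$. Then $d = O(\log n)$. Indeed, by Chebyshev's estimates there is an absolute constant $C$ such that the product of the primes between $\log(16n^2)$ and $C \log n$ exceeds $n$, and one of these primes does not divide $n$.

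  Put $L = K \otimes_{\FF_p} \FF_Q$. This is a field of degree $n$ over $\FF_Q$. We write $\sigma$ for the map $z \mapsto z^Q$, both on $L$ and on an algebraic closure $\overline{L}$.

  The next proposition gives the model of Couveignes and Lercier \cite{CL08, CL09}. We include the short proof.

  \begin{proposition}
   \label{prop:model}
   There are an elliptic curve $E/\FF_Q$ in Weierstrass form, a point $T \in E(\FF_Q)$ of order $n$, and a point $P = (\xi, \eta) \in E(L)$, such that $\sigma P = P + T$ and $L = \FF_Q(\xi)$.
  \end{proposition}

  \begin{proof}
   There are two integers $a \in [0, 2n)$ with $a \equiv Q + 1 \pmod n$. If $p \mid n$, both are $1$ modulo $p$. If $p \nmid n$, at most one of them is divisible by $p$. In either case Theorem \ref{thm:ruck} gives a curve $E$ for which $E(\FF_Q)$ is cyclic of order divisible by $n$. Let $T \in E(\FF_Q)$ have order $n$.

   The isogeny $\sigma - 1$ is surjective on $E(\overline L)$, so there is a point $P$ with $\sigma P = P + T$. Then $\sigma^i P = P + iT$ for all $i$. Hence $P$ has exactly $n$ conjugates, and lies in $E(L)$.

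   Suppose that $\sigma^i \xi = \xi$ for some $0 < i < n$. Then $P + iT = -P$, so $2P \in E(\FF_Q)$. This gives $2T = \sigma(2P) - 2P = 0$, which is impossible for $n \ge 3$.
  \end{proof}

  We fix such $E$, $T$ and $P$, with $E$ given by
  \[ y^2 + \alpha_1 xy + \alpha_3 y = x^3 + \alpha_2 x^2 + \alpha_4 x + \alpha_6. \]
  Until \S\ref{sect:mainfields}, elements of $L$ are written in the $\FF_Q$-basis $1, \xi, \dots, \xi^{n-1}$.

  Let $A = \FF_Q[x] \oplus \FF_Q[x]\, y$ be the affine coordinate ring of $E$. Let $A_w \subset A$ be the space of functions with a pole of order at most $w$ at the origin; thus $x \in A_2$ and $y \in A_3$. A product $A_w \times A_w \to A_{2w}$ takes $\Ot(w)$ operations in $\FF_Q$. Evaluation at $P$ is a map $A_w \to L$ which takes $\Ot(w + n)$ operations. To perform it, substitute for $y$ the fixed polynomial which expresses $\eta$ in terms of $\xi$, and reduce modulo the minimal polynomial of $\xi$.

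  \begin{lemma}
   \label{lemma:conjugates}
   For $0 \le i < n$ there are $U_i, V_i \in A_6$, with $V_i(P) \ne 0$, such that $\sigma^i \xi = U_i(P)/V_i(P)$.
  \end{lemma}

  \begin{proof}
   Take $U_0 = x$ and $V_0 = 1$. For $i > 0$ write $iT = (x_i, y_i)$. We have $\xi \ne x_i$, because $\xi \notin \FF_Q$. Since $\sigma^i \xi$ is the $x$-coordinate of $P + iT$, the addition law allows us to take $V_i = (x - x_i)^2$ and
   \[ U_i = (y - y_i)^2 + \alpha_1 (y - y_i)(x - x_i) - (\alpha_2 + x + x_i)(x - x_i)^2. \qedhere \]
  \end{proof}

 \subsection{Powers of linear elements}

  \begin{proposition}
   \label{prop:linear}
   Fix $c \in \FF_Q$. The map $e \mapsto (\xi - c)^e$ on $[0, Q^n)$ has a circuit of size $\Ot(n \log^2 Q)$.
  \end{proposition}

  \begin{proof}
   Expand $e$ in radix $Q$, and write each digit in binary. This gives
   \[ e = \sum_{0 \le s < \log Q} 2^s \sum_{i=0}^{n-1} e_{is} Q^i, \qquad e_{is} \in \{0, 1\}. \]
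   Since $(\xi - c)^{Q^i} = \sigma^i \xi - c$, we have
   \[ (\xi - c)^e = \prod_s z_s^{2^s}, \qquad \text{where } z_s = \prod_{i=0}^{n-1} (\sigma^i \xi - c)^{e_{is}}. \]
   Given the $z_s$, Horner's rule needs $O(\log Q)$ multiplications in $L$. So it suffices to compute each $z_s$ with $\Ot(n \log Q)$ gates.

   Put $W_i = U_i - cV_i$ if $e_{is} = 1$, and $W_i = V_i$ if $e_{is} = 0$. By Lemma \ref{lemma:conjugates},
   \[ z_s = \frac{(W_0 W_1 \cdots W_{n-1})(P)}{V_0(P) V_1(P) \cdots V_{n-1}(P)}. \]
   The denominator is a fixed element of $L^\times$. We form the product of the $W_i$ in the ring $A$, along a balanced binary tree. At height $h$ there are $O(n/2^h)$ partial products, and each lies in $A_{6 \cdot 2^h}$. So the whole tree takes $\Ot(n)$ operations in $\FF_Q$. One evaluation at $P$, and one multiplication by the fixed inverse of the denominator, take $\Ot(n)$ more.
  \end{proof}

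  \begin{lemma}
   \label{lemma:generate}
   There is an integer $r = O(\log(n \log Q))$ with the following property. If $c_1, \dots, c_r$ are independent uniform elements of $\FF_Q$, then with probability at least $1/2$ the elements $\xi - c_1, \dots, \xi - c_r$ generate $L^\times$.
  \end{lemma}

  \begin{proof}
   Let $\ell$ be a prime dividing $Q^n - 1$. By Theorem \ref{thm:katz}, the proportion of $c \in \FF_Q$ for which $\xi - c$ is an $\ell$-th power in $L$ is
   \[ \frac{1}{\ell Q} \sum_{\chi^\ell = 1} \sum_{c \in \FF_Q} \chi(\xi - c) \le \frac 1\ell + \frac{n-1}{\sqrt Q} \le \frac 34. \]
   Elements of the cyclic group $L^\times$ generate it unless they are all $\ell$-th powers for one such $\ell$. There are at most $n \log Q$ such primes, so the probability of failure is at most $(3/4)^r n \log Q$.
  \end{proof}

 \subsection{Powers of an arbitrary element}
  \label{sect:mainfields}

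  The following statement contains Theorem \ref{thm:intro2}.

  \begin{theorem}
   \label{thm:fields}
   Let $p$ be a prime, $n \ge 1$ and $g \in \FF_{p^n}^\times$. Fix a basis of $\FF_{p^n}$ over $\FF_p$, and consider the map which sends $e \in [0, p^n)$ to the coordinates of $g^e$.
   \begin{enumerate}[(i)]
    \item If the basis is normal, the map has a circuit of size $\Ot(n \log^2 p)$.
    \item If the basis is a polynomial basis, then for every $\ve > 0$ the map has a circuit of size $\Ot(n \log^2 p) + O_\ve\big((n \log p)^{1+\ve}\big)$.
   \end{enumerate}
  \end{theorem}

  \begin{proof}
   For $n \le 2$ repeated squaring suffices, so let $n \ge 3$. By Lemma \ref{lemma:generate} we may fix $c_1, \dots, c_r \in \FF_Q$, and integers $\lambda_j \in [0, Q^n - 1)$, such that
   \begin{equation}
    \label{eq:logs}
    g = (\xi - c_1)^{\lambda_1} \cdots (\xi - c_r)^{\lambda_r}
   \end{equation}
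   in $L$. On input $e$, the circuit computes $e_j = e \lambda_j \bmod (Q^n - 1)$ for each $j$. It finds the elements $(\xi - c_j)^{e_j}$ by Proposition \ref{prop:linear}, and multiplies them together. This gives $g^e$ in the basis $1, \xi, \dots, \xi^{n-1}$ of $L/\FF_Q$. As $\log Q = O(\log n \log p)$, the size so far is
   \[ r \cdot \Ot(n \log^2 Q) = \Ot(n \log^2 p). \]

   The given basis of $K/\FF_p$ is also a basis of $L/\FF_Q$, and an element of $K$ has the same coordinates in both. A normal basis remains normal, since restriction is an isomorphism $\Gal(L/\FF_Q) \to \Gal(K/\FF_p)$. So (i) follows from Proposition \ref{prop:normal} in the appendix.

   For (ii), let the basis be $1, \beta, \dots, \beta^{n-1}$, and let $f$ be the minimal polynomial of $\beta$. Write $\xi = h(\beta)$ with $h \in \FF_Q[x]$ of degree less than $n$. The required change of basis is $a \mapsto a(h) \bmod f$, and we apply Theorem \ref{thm:KU} with $\ve/2$ in place of $\ve$.
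  \end{proof}

\section{The cost of precomputation}
 \label{sect:precomputation}

 \subsection{Residue rings}

  \begin{proposition}
   Given $N$ and $g$, and oracles for integer factoring and for discrete logarithms modulo prime powers, a circuit as in Theorem \ref{thm:intro1}(i) can be constructed in expected polynomial time.
  \end{proposition}

  \begin{proof}
   After factoring $N$, we may suppose that it is a prime power and that $n \ge 4$. Put $t = \lfloor \sqrt n \rfloor$, and draw a random factor base $a_1, \dots, a_m$. Here $m = O(\sqrt n \log n)$.

   The oracles identify $(\ZZ/N\ZZ)^\times$ with a product of at most two explicit cyclic groups. By linear algebra over $\ZZ$ we test whether the $a_i$ generate it, and start again if they do not. We then find a basis of the lattice
   \[ \Lambda = \Big\{ v \in \ZZ^m : \prod_i a_i^{v_i} \equiv 1 \pmod N \Big\}, \]
   and for each $j$ an integer solution of \eqref{eq:table}.

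   The solutions for a given $j$ form a coset of $\Lambda$. In polynomial time, Babai's algorithm \cite{babai} finds a member of this coset whose Euclidean norm is at most $2^{m/2}$ times the minimum. By Theorem \ref{thm:factorbase}, with probability at least $1/2$ all the vectors found have norm at most $2^{m/2} \sqrt m \cdot 2^{t+3} n$. If they do not, we start again.

   The entries of the resulting matrix $V$ have length $O(\sqrt n \log n)$, but they may be negative. Let $W$ be a fixed bound, also of length $O(\sqrt n \log n)$, for all possible values of $|w_i|$ in the proof of Theorem \ref{thm:tradeoff}. The circuit applies Lemma \ref{lemma:powerproduct} to the exponents $w_i + W$, and multiplies the result by the fixed residue $(a_1 \cdots a_m)^{-W}$. Its size is still $\Ot(n^{3/2})$.
  \end{proof}

  \begin{remark}
   By Shor's algorithms \cite{shor}, this classical circuit can therefore be produced in quantum polynomial time. For much smaller $t$, the factor $2^{m/2}$ is too large. This is why we claim only existence in Theorem \ref{thm:intro1}(ii).
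  \end{remark}

 \subsection{Finite fields}

  Kleinjung and Wesolowski \cite{KW22} proved that discrete logarithms in $\FF_{p^\nu}^\times$ can be computed in expected time $(p\nu)^{2\log \nu + O(1)}$.

  \begin{proposition}
   For fixed $p$, the circuits of Theorem \ref{thm:intro2} can be constructed in expected time $n^{O(\log n)}$.
  \end{proposition}

  \begin{proof}
   We have $Q = n^{O(1)}$, so $E$ and $T$ can be found by exhaustive search. The function $x^Q V_1 - U_1 \in A$ is non-zero and vanishes at $P$. Its norm to $\FF_Q[x]$ has degree $O(Q)$. We find $P$ by computing the roots of this norm in $L$ and testing the corresponding points.

   Choose $c_1, \dots, c_r \in \FF_Q$ and residues $\kappa_1, \dots, \kappa_r$ modulo $Q^n - 1$ uniformly at random, and put $g_0 = \prod_j (\xi - c_j)^{\kappa_j}$. If the $\xi - c_j$ generate $L^\times$, then $g_0$ is uniform in $L^\times$. So by Lemma \ref{lemma:generate}, $g_0$ is a generator with probability $\Omega(1/\log n)$.

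   Run the algorithm of \cite{KW22} on $g_0$ and $g$ for at most twice its expected time bound, and check whether its output $\lambda$ satisfies $g_0^\lambda = g$. An expected $O(\log n)$ attempts suffice. We then have \eqref{eq:logs}, with $\lambda_j \equiv \lambda \kappa_j$. All the other fixed data in the circuit are found in polynomial time, by linear algebra and a search through $\FF_Q$.
  \end{proof}

\appendix

\section{Conversion to a normal basis}

 We keep the notation of \S\ref{sect:fieldsetup}, and write $\Tr$ for the trace from $L$ to $\FF_Q$. Normal bases obtained from functions of small degree on $E$ were introduced in \cite{CL09}. For our purpose any such function will do, and Artin's proof of the normal basis theorem provides one.

 \begin{lemma}
  \label{lemma:artin}
  There is a $c \in \FF_Q$ such that the conjugates of $\theta = 1/(\xi - c)$ form a basis of $L/\FF_Q$.
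 \end{lemma}

 \begin{proof}
  Let $F$ be the minimal polynomial of $\xi$, and put
  \[ \Delta(x) = \det \Big( \frac{F(x)}{x - \sigma^{i-j}\xi} \Big)_{0 \le i, j < n} \in L[x]. \]
  This polynomial has degree at most $n(n-1)$, and $\Delta(\xi) = F'(\xi)^n \ne 0$. As $Q > n(n-1)$, there is a $c \in \FF_Q$ with $\Delta(c) \ne 0$. For this $c$ the matrix $(\sigma^{i-j}\theta)$ is invertible, so the conjugates of $\theta$ are linearly independent over $\FF_Q$.
 \end{proof}

 \begin{proposition}
  \label{prop:normal}
  The change of coordinates from the basis $1, \xi, \dots, \xi^{n-1}$ to any normal basis of $L/\FF_Q$ has a linear circuit of size $\Ot(n)$ over $\FF_Q$.
 \end{proposition}

 \begin{proof}
  Take $c$ and $\theta$ from Lemma \ref{lemma:artin}. By Lemma \ref{lemma:conjugates}, the map
  \[ \Phi : \FF_Q^n \to L, \qquad (b_i) \longmapsto \sum_i b_i\, \sigma^i \theta \]
  sends $(b_i)$ to the value at $P$ of $\sum_i b_i V_i/(U_i - cV_i)$. Add these fractions along a balanced binary tree, keeping numerators and denominators in $A$. At height $h$ these lie in $A_{6 \cdot 2^h}$. The denominators are fixed and do not vanish at $P$, so every multiplication has a fixed operand. Finally, evaluate the numerator at $P$ and multiply by the fixed inverse of the value of the denominator. This is a linear circuit of size $\Ot(n)$ for $\Phi$.

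  The transpose of $\Phi$ therefore has a linear circuit of size $\Ot(n)$ as well. It takes the values of a linear form on $1, \xi, \dots, \xi^{n-1}$ to its values on the elements $\sigma^i \theta$. Given $z \in L$, we apply this to the form $\Tr(z\, \cdot)$. The values of this form on the powers of $\xi$ are obtained from the coordinates of $z$ by the fixed Hankel matrix $(\Tr \xi^{i+j})$, that is, by one multiplication by a fixed polynomial. Thus all the traces $\Tr(z\, \sigma^i \theta)$ are computed with $\Ot(n)$ operations.

  Order the given normal basis as $(\sigma^i \beta)_i$. Its dual basis for the trace pairing has the form $(\sigma^i \beta^*)_i$, and we may write $\beta^* = \sum_j b_j^*\, \sigma^j \theta$ with fixed $b_j^* \in \FF_Q$. The $i$-th coordinate of $z$ is then
  \[ \Tr(z\, \sigma^i \beta^*) = \sum_j b_j^* \Tr(z\, \sigma^{i+j} \theta). \]
  These $n$ sums form a cyclic convolution with a fixed vector, which takes $\Ot(n)$ further operations.
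 \end{proof}

\end{document}
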